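\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OP}{\mathbb{OP}^2}
\newcommand{\HP}{\mathbb{HP}^2}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
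\newcommand{\hS}{\widehat S}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}

\title[Isoparametric hypersurfaces of the Cayley plane]{Isoparametric hypersurfaces and polar foliations of the Cayley projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected isoparametric hypersurface of the Cayley projective plane is an open part of a geodesic sphere or of a tube around a totally geodesic quaternionic projective plane. No completeness is assumed. This settles the classification problem in the only compact symmetric space of rank one where it cannot be lifted to a sphere. An iterated Bochner identity extends the hypersurface to a global family, and a cubic identity for the shape operators shows that the smaller focal set of this family is totally geodesic. As a further application, we classify the polar foliations of the Cayley projective plane: there are eight nontrivial ones, and exactly one of them is inhomogeneous.
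\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec_intro}

A connected embedded hypersurface $\Sigma$ of a Riemannian manifold is isoparametric if, near each of its points, $\Sigma$ and its nearby parallel hypersurfaces have constant mean curvature. Equivalently, $\Sigma$ is locally a regular level set of a function $f$ satisfying
\begin{align}\label{eq_iso}
	|\nabla f|^2=a(f),\qquad \Delta f=b(f)
\end{align}
for some functions $a$ and $b$; see Wang \cite{wang}. The principal orbits of isometric actions of cohomogeneity one are the basic examples, and they are called homogeneous.

The classification in round spheres goes back to Cartan \cite{cartan} and M\"unzner \cite{munzner}. It includes the inhomogeneous families of \cite{ot,fkm}, and its last cases were treated in \cite{ccj,miyaoka,chi}. In complex and quaternionic projective spaces, the Hopf fibrations reduce the problem to the spherical one. This reduction was used by Park \cite{park}, and the classification was carried out by Dom\'inguez-V\'azquez \cite{dv}, Dom\'inguez-V\'azquez and Gorodski \cite{dg}, and Dom\'inguez-V\'azquez and Kollross \cite{dk}. Both kinds of projective spaces contain inhomogeneous examples.

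The remaining compact symmetric space of rank one is the Cayley projective plane $\OP$. It is not the base of a Hopf fibration, and to our knowledge its isoparametric hypersurfaces have not been classified. The homogeneous ones are the geodesic spheres and the tubes around a totally geodesic $\HP$ \cite{iwata}. Murphy \cite{murphy} obtained classification results for curvature-adapted hypersurfaces, that is, when the shape operator commutes with the normal Jacobi operator. For closed hypersurfaces, the distribution of the focal points is described by the theory of Terng and Thorbergsson \cite{tt}, and their multiplicities were studied by Tang \cite{tang} with topological methods.

Let $M=\OP$, normalized so that its sectional curvatures fill the interval $[1,4]$, and let $\Sigma$ be an isoparametric hypersurface of $M$. We show in Section \ref{sec_bochner} that $\Sigma$ lies in a regular level set of a function $f\colon M\to[-1,1]$ which satisfies
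\begin{align}\label{eq_cm}
	|\nabla f|^2=g^2(1-f^2),\qquad \Delta f=-g(g+22)f+\frac{g^2}{2}(m_--m_+),
\end{align}
where $g$, $m_+$ and $m_-$ are positive integers with $g(m_++m_-)=44$. The focal sets $N_\pm=f^{-1}(\pm1)$ are closed connected submanifolds of codimension $m_\pm+1$. Changing the sign of $f$ exchanges $m_+$ and $m_-$, so we may assume that $m_+\geq m_-$. Then
\[
	N=N_+
\]
is the focal set of smaller dimension. The main step of the classification is the following.

\begin{theorem}\label{thm_focal}
Let $\Sigma$ be an isoparametric hypersurface of $\OP$, and let $N$ be its focal set of smaller dimension. Then $N$ is a point or a totally geodesic submanifold of dimension eight.
\end{theorem}

Since $\Sigma$ lies in a tube around $N$, this leads to the complete list.

\begin{theorem}\label{thm_main}
A connected hypersurface of $\OP$ is isoparametric if and only if it is an open part of one of the following:
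\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item a geodesic sphere of radius $r\in(0,\pi/2)$, which is a principal orbit of $\Spin(9)$;
\item a tube of radius $r\in(0,\pi/4)$ around a totally geodesic $\HP$, which is a principal orbit of $\Sp(3)\cdot\Sp(1)$.
\end{enumerate}
In particular, every isoparametric hypersurface of $\OP$ is an open part of a homogeneous one.
\end{theorem}

The theorem is local, and it assumes nothing about the principal curvatures. Its conclusion is special to the compact plane, since the Cayley hyperbolic plane contains inhomogeneous isoparametric hypersurfaces \cite{dd}.

\subsection*{Further applications}

A singular Riemannian foliation is polar if every regular point lies in a section, that is, a complete totally geodesic submanifold which meets all leaves orthogonally and whose dimension is the codimension of the regular leaves. We call it trivial if it has a single leaf or if all its leaves are points, and homogeneous if its leaves are the orbits of an isometric action. Polar foliations of the complex and quaternionic projective spaces are the subject of \cite{dv,dg,dk}, and those of symmetric spaces of higher rank were studied by Lytchak \cite{lytchak2}. On $\OP$, the homogeneous ones are known from the work of Podest\`a and Thorbergsson \cite{pt} and of Gorodski and Kollross \cite{gk}.

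Fix $p\in\OP$. Its cut locus is a round sphere $\Sph^8$, and $h(\xi)=\exp_p(\frac\pi2\xi)$ is the Hopf map from the unit sphere of $T_pM$ onto $\Sph^8$. For $0\leq a\leq3$, let $\F_a$ be the partition of $\OP$ into the sets
\begin{align}\label{eq_Fa}
	\{\exp_p(t\xi):\ |\xi|=1,\ h(\xi)\in O\},\qquad 0\leq t\leq\frac\pi2,
\end{align}
where $O$ runs over the orbits of $\SO(a+1)\times\SO(8-a)$ in $\Sph^8$. The sets $h^{-1}(O)$ form the Clifford families of \cite{fkm}; see also \cite{radeschi}.

\begin{theorem}\label{thm_polar}
Up to isometries, the nontrivial polar foliations of $\OP$ are the following:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item the orbit foliations of $\Spin(9)$ and $\Sp(3)\cdot\Sp(1)$, of codimension one;
\item the foliations $\F_0$, $\F_1$, $\F_2$ and $\F_3$, of codimension two;
\item the orbit foliations of $\SO(3)\cdot\mathrm{G}_2$ and $\SU(3)\cdot\SU(3)$, of codimension two.
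\end{enumerate}
All of them are homogeneous, except $\F_3$.
\end{theorem}

\subsection*{Strategy of proof}

We follow the plan used by Hor\'acio \cite{horacio} for shrinking Ricci solitons with constant scalar curvature, whose potential functions satisfy \eqref{eq_iso}; see also \cite{lloqwz,horacio2}. There, the identities which hold on the tubes are differentiated at the focal set, and linear algebra special to dimensions two and three forces the second fundamental form to vanish. Here the focal set has dimension eight, but the ambient curvature is known. This allows us to use the identities of all orders at once.

We collect them in a symmetric operator $\hS_\xi$, obtained by adding seven rows and columns to the shape operator $S_\xi$. Its characteristic polynomial determines the volume density of the tubes (Lemma \ref{lem_density}). The corresponding operator in a complex or quaternionic projective space is the shape operator of the Hopf lift, as in \cite{park}. In $\OP$ there is no lift, but the operator still makes sense at each point.

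The density formula gives \eqref{eq_cm} near $\Sigma$. We then apply the Laplacian repeatedly to a Bochner formula, as is done once in \cite{horacio}, and bound all derivatives of $f$. This extends $f$ to $M$. The step is a version, in terms of Killing fields, of M\"unzner's proof that his function is a polynomial \cite{munzner}. A rank estimate and two topological arguments leave only $(g,m_+,m_-)=(2,15,7)$ and $(4,7,4)$. The use of topology at this point follows \cite{munzner,gh,tang}, and we claim no novelty for the list of multiplicities.

In the case $(4,7,4)$ we have $\hS_\xi^3=\hS_\xi$. If the normal space is a Cayley line, then polarization gives a Clifford system which is too large for $T_pN$. Otherwise, $T_pN$ is covered in two different ways by four-dimensional subspaces, and on each of them half of the normal components of $\II$ vanish. Every tangent vector lies in one subspace of each kind, and the two halves are complementary. Hence $\II=0$.

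Sections \ref{sec_prelim} to \ref{sec_bochner} construct $f$, and Section \ref{sec_mult} determines the multiplicities. Theorems \ref{thm_focal} and \ref{thm_main} are proved in Section \ref{sec_eight}, and Theorem \ref{thm_polar} in Section \ref{sec_polar}. Appendix \ref{app_examples} checks that the foliations $\F_a$ are polar.

\section{Preliminaries}\label{sec_prelim}

We recall the geometry of $M=\OP=\mathrm{F}_4/\Spin(9)$; see \cite[Chapter 3]{besse}. It is a simply connected symmetric space of dimension $16$, with cohomology ring $\mathbb{Z}[x]/(x^3)$, where $\deg x=8$. Its geodesics are closed of length $\pi$, and its injectivity radius is $\pi/2$. The complement of a point retracts onto its cut locus, a totally geodesic sphere $\Sph^8$ of curvature $4$, on which the isotropy group acts as $\SO(9)$. The map $h\colon\Sph^{15}\to\Sph^8$ is a Riemannian submersion with totally geodesic fibers.

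The fibers of $h$ are the unit spheres of eight-dimensional subspaces of $T_pM$, called Cayley lines, or simply lines. Each nonzero vector $\xi$ lies in a unique line $L_\xi$. Thus two distinct lines meet only at the origin and together span $T_pM$. The orthogonal complement of a line is a line. For a unit vector $\xi$, we write $L'_\xi=L_\xi\cap\xi^\perp$. The Jacobi operator $R(\cdot,\xi)\xi$ is parallel along $\gamma_\xi(t)=\exp_p(t\xi)$, and it equals
\begin{align}\label{eq_jacobi}
	4\Id\ \text{ on } L'_\xi,\qquad \Id\ \text{ on } L_\xi^\perp.
\end{align}

By Wolf \cite{wolf}, a proper complete connected totally geodesic submanifold of positive dimension is either a sphere $\Sph^j$ of radius $\frac12$, with $j\leq8$, or one of the planes $\RP$, $\CP$ and $\HP$. The tangent spaces of the spheres are contained in lines, and those of the planes are not. Submanifolds of the same type are congruent. Every tangent plane of curvature one is tangent to a totally geodesic $\RP$.

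Let $N$ be a submanifold of $M$ of dimension $k\leq15$. Fix $p\in N$, and write $T=T_pN$ and $E=T^\perp$. For a unit vector $\xi\in E$, the shape operator is given by $\inner{S_\xi X}{X'}=\inner{\II(X,X')}{\xi}$. We denote by $P_V$ the orthogonal projection onto a subspace $V$, and we use the Hilbert--Schmidt norm for operators.

An $N$-Jacobi field along $\gamma_\xi$ is a Jacobi field $J\perp\gamma_\xi'$ with $J(0)\in T$ and $J'(0)+S_\xi J(0)\in E$. These are the variation fields of families of unit speed geodesics normal to $N$. They form a space of dimension $15$, on which $\inner{J_1'}{J_2}=\inner{J_1}{J_2'}$. In a parallel frame, they are the columns of the Jacobi tensor $Y_\xi(t)$ on $\xi^\perp$ with
\[
	Y_\xi(0)=P_T,\qquad Y_\xi'(0)=-S_\xi P_T+P_{E\cap\xi^\perp}.
\]
We set $\theta_\xi(t)=\det Y_\xi(t)$. For small $t>0$, the quotient $\theta_\xi'/\theta_\xi$ is the Laplacian of the distance to $N$ at $\gamma_\xi(t)$. By the symmetry above, $Y_\xi'(t)$ maps $\ker Y_\xi(t)$ isomorphically onto the orthogonal complement of $\im Y_\xi(t)$. Hence the order of $t$ as a zero of $\theta_\xi$ is $\dim\ker Y_\xi(t)$.

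\section{The shape operators at a focal set}\label{sec_shape}

We keep the notation of Section \ref{sec_prelim}. Let $B_\xi\colon L'_\xi\to T$ be the restriction of $P_T$. On the abstract orthogonal sum $T\oplus L'_\xi$, of dimension $k+7$, we define the symmetric operator
\begin{align}\label{eq_hat}
	\hS_\xi=\begin{pmatrix}S_\xi&B_\xi\\ B_\xi^*&0\end{pmatrix}.
\end{align}

\begin{lemma}\label{lem_density}
For every unit normal vector $\xi$,
\begin{align}\label{eq_density}
	\theta_\xi(t)=(\sin t)^{15-k}\det\big(\cos t\,\Id-\sin t\,\hS_\xi\big).
\end{align}
In particular, for $0<t<\pi$, the multiplicity of $\cot t$ as an eigenvalue of $\hS_\xi$ is $\dim\ker Y_\xi(t)$. Moreover, $\theta_\xi(t)$ is real analytic in $\xi$, and $\theta_{-\xi}(t)=(-1)^{15-k}\theta_\xi(-t)$.
\end{lemma}

\begin{proof}
By \eqref{eq_jacobi}, $Y_\xi=CY_\xi(0)+DY_\xi'(0)$, where $C=\cos t$ and $D=\sin t$ on $L_\xi^\perp$, while $C=\cos2t$ and $D=\sin t\cos t$ on $L'_\xi$. For $0<t<\pi/2$, put $\mu=\cot t$. Since $2\cot2t=\mu-\mu^{-1}$, we have $D^{-1}C=\mu\Id-\mu^{-1}P_{L'_\xi}$. The operator $D^{-1}Y_\xi$ is the identity on $E\cap\xi^\perp$, so it is block triangular, and
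\[
	\theta_\xi(t)=\sin^{15}t\,\cos^7t\,\det\big(\mu\Id-S_\xi-\mu^{-1}B_\xi B_\xi^*\big).
\]
By the Schur complement formula, the last determinant is $\mu^{-7}\det(\mu\Id-\hS_\xi)$. This proves \eqref{eq_density} for these values of $t$, hence for all $t$. The operator $S_\xi$ is linear in $\xi$, and $B_\xi B_\xi^*$ is polynomial in $\xi$ by \eqref{eq_jacobi}, which gives the analyticity. Finally, $\hS_{-\xi}$ is conjugate to $-\hS_\xi$ by $\operatorname{diag}(\Id,-\Id)$.
\end{proof}

\begin{lemma}\label{lem_algebra}
For every unit normal vector $\xi$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\ker B_\xi^*=T\cap L_\xi^\perp$, and $\rank B_\xi=8-\dim(E\cap L_\xi)=k-\dim(T\cap L_\xi^\perp)$;
\item $\rank\hS_\xi=2\rank B_\xi+\rank S_\xi^0$, where $S^0_\xi$ is the restriction of the bilinear form $S_\xi$ to $T\cap L_\xi^\perp$;
\item $|\hS_\xi|^2=|S_\xi|^2+2|B_\xi|^2$;
\item if $\hS_\xi^3=\hS_\xi$, then the bilinear form $S_\xi$ vanishes on $\im B_\xi$.
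\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\ker B_\xi=E\cap L'_\xi$. A vector of $T$ is orthogonal to $\xi$, so it is orthogonal to $L'_\xi$ if and only if it is orthogonal to $L_\xi$.

(ii) Split $T=\im B_\xi\oplus\ker B_\xi^*$. The map $B_\xi$ is an isomorphism from $(\ker B_\xi)^\perp$ onto $\im B_\xi$. Row and column operations with this block and its transpose remove every block of $S_\xi$ except $S^0_\xi$.

Item (iii) is clear from \eqref{eq_hat}. For (iv), the lower right block of $\hS_\xi^3$ is $B_\xi^*S_\xi B_\xi$.
\end{proof}

We now apply Lemma \ref{lem_density} to an isoparametric hypersurface and to its local focal sets. The reflection argument below is the one used in spheres \cite{munzner}.

\begin{proposition}\label{prop_local}
Every point of an isoparametric hypersurface $\Sigma$ has a neighborhood in $M$ on which $\Sigma$ is a regular level set of a solution of \eqref{eq_cm}, for some positive integers $g$, $m_+$, $m_-$ with $g(m_++m_-)=44$.
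\end{proposition}

\begin{proof}
We shrink $\Sigma$ around the given point whenever necessary. Choose a unit normal field $\xi$, and write $\gamma_y=\gamma_{\xi(y)}$. Since the parallel hypersurfaces have constant mean curvature, the function $\theta=\theta_{\xi(y)}$ does not depend on $y\in\Sigma$. By \eqref{eq_density} with $k=15$, it has period $\pi$, and
\begin{align}\label{eq_product}
	\theta(t)=\mathrm{const}\cdot\prod_{j=1}^{22}\sin(t-t_j),\qquad 0<t_j<\pi.
\end{align}

Let $t_0\in\R$ be a zero of $\theta$, of order $m$. The map $\phi(y)=\gamma_y(t_0)$ has constant rank $15-m$, so it is a submersion onto a submanifold $N_0$ of codimension $m+1$. The geodesics $\gamma_y$ are normal to $N_0$. Hence the $\Sigma$-Jacobi fields along $\gamma_y$ are $N_0$-Jacobi fields, and the two spaces agree by dimension. Therefore the density of $N_0$ satisfies
\begin{align}\label{eq_shift}
	\theta_\zeta(s)=c\,\theta(t_0+s),\qquad \zeta=\gamma_y'(t_0).
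\end{align}
The constant $c$ does not depend on $y$, because $\theta_\zeta(s)/s^m\to1$ as $s\to0$.

Fix $p\in N_0$. The map $y\mapsto\gamma_y'(t_0)$ sends the $m$-dimensional fiber $\phi^{-1}(p)$ into the unit normal sphere $\Sph^m$ at $p$. It is an immersion, since a nonzero Jacobi field which vanishes at $t_0$ has nonzero derivative there. So \eqref{eq_shift} holds for $\zeta$ in an open subset of $\Sph^m$. As $m\geq1$, the sphere is connected, and \eqref{eq_shift} holds on all of it by analyticity. Comparing $\zeta$ with $-\zeta$ by Lemma \ref{lem_density}, we get
\[
	\theta(t_0-s)=(-1)^m\theta(t_0+s).
\]

The zeros of $\theta$, counted with their orders, are thus symmetric about each one of them. Hence they form an arithmetic progression of step $\pi/g$, for a positive integer $g$, and their orders alternate between two values. These values agree if $g$ is odd. Now let $t_0$ be the largest negative zero, $m_+$ its order, and $m_-$ the order of the next zero. Counting the zeros in a period gives $g(m_++m_-)=44$.

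Let $r$ be the signed distance to $\Sigma$ minus $t_0$, so that $0<r<\pi/g$ near $\Sigma$. Using $\sum_{j=0}^{n-1}\cot(x-j\pi/n)=n\cot nx$ in the logarithmic derivative of \eqref{eq_product}, we obtain
\begin{align}\label{eq_lap_r}
	\Delta r=\frac g2\Big(m_+\cot\frac{gr}{2}-m_-\tan\frac{gr}{2}\Big).
\end{align}
Then $f=\cos gr$ satisfies $|\nabla f|^2=g^2(1-f^2)$ and
\[
	\Delta f=-g^2f-\frac{g^2}{2}\big(m_+(1+f)-m_-(1-f)\big),
\]
which is \eqref{eq_cm}.
\end{proof}

\section{A Bochner identity and the global focal sets}\label{sec_bochner}

Let $K_1,\ldots,K_{52}$ be a basis of the Killing fields of $M$, orthonormal for the bi-invariant inner product of $\mathfrak f_4$ which induces the metric. These fields commute with $\Delta$, and $\sum_i(K_i\psi)^2=|\nabla\psi|^2$ for every function $\psi$. Since $M$ is symmetric, each geodesic $t\mapsto\exp_x(tv)$ is an integral curve of a field $\sum_ia_iK_i$ with $\sum_ia_i^2=|v|^2$.

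Let $f$ be a solution of \eqref{eq_cm} on an open set, and put $\lambda=g(g+22)$. Let $u$ be the function which differs from $f$ by a constant and satisfies $\Delta u=-\lambda u$. It is real analytic. For $j\geq0$, set
\[
	e_j=\sum_{i_1,\ldots,i_j}\big(K_{i_1}\cdots K_{i_j}u\big)^2.
\]

\begin{lemma}\label{lem_bochner}
For every $j\geq0$,
\begin{align}\label{eq_bochner}
	\frac12\Delta e_j=e_{j+1}-\lambda e_j.
\end{align}
Consequently, $e_j\leq A^{2j+2}$ for a constant $A$ which depends only on $g$ and $m_\pm$.
\end{lemma}

\begin{proof}
Each function $\psi=K_{i_1}\cdots K_{i_j}u$ satisfies $\Delta\psi=-\lambda\psi$, so that $\frac12\Delta\psi^2=\sum_i(K_i\psi)^2-\lambda\psi^2$. Summing gives \eqref{eq_bochner}, and thus $e_j=(\frac12\Delta+\lambda)^ju^2$. By \eqref{eq_cm}, the operator $\frac12\Delta+\lambda$ acts on the polynomials in $f$ of degree at most two by a fixed $3\times3$ matrix. Since $u^2$ is such a polynomial and $|f|\leq1$, the bound follows.
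\end{proof}

\begin{proposition}\label{prop_global}
Every isoparametric hypersurface of $M$ is an open part of a regular level set of a real analytic solution of \eqref{eq_cm} defined on all of $M$.
\end{proposition}

\begin{proof}
Let $f$ be a solution near a point $x$. By Lemma \ref{lem_bochner} and the Cauchy--Schwarz inequality,
\[
	\Big|\frac{\mathrm{d}^j}{\mathrm{d}t^j}\Big|_{t=0}u(\exp_xtv)\Big|\leq A^{j+1}|v|^j,\qquad v\in T_xM.
\]
So the Taylor term of degree $j$ of $u\circ\exp_x$ is bounded by $A^{j+1}/j!$ on the real unit ball. By polarization, it is bounded by $(2\mathrm{e})^jA^{j+1}/j!$ on the complex unit ball. Hence the Taylor series is entire, and the germ of $f$ at $x$ extends to the ball of radius $\pi/2$ around $x$. The extension solves \eqref{eq_cm} by analyticity, so the same argument applies at each of its points. Thus the germ can be continued along every path. Since $M$ is simply connected, it extends to $M$.

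Apply this to the function of Proposition \ref{prop_local} at one point of $\Sigma$. That proposition also shows that $\Sigma$ is real analytic. As $\Sigma$ is connected, the extension is constant on it, with a value in $(-1,1)$. This value is regular by \eqref{eq_cm}.
\end{proof}

From now until the end of Section \ref{sec_eight}, $f$ is this global solution and $N_\pm=f^{-1}(\pm1)$.

\begin{proposition}\label{prop_structure}
The sets $N_\pm$ are closed connected submanifolds of codimension $m_\pm+1$. The normal exponential map of $N_\pm$ is a diffeomorphism from the open disc bundle of radius $\pi/g$ onto $M\setminus N_\mp$. Moreover, $g\in\{2,4,22\}$, and every unit normal vector $\xi$ of $N_+$ satisfies
\begin{align}\label{eq_theta_focal}
	\theta_\xi(t)=\Big(\frac2g\sin\frac{gt}{2}\Big)^{m_+}\Big(\cos\frac{gt}{2}\Big)^{m_-}.
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq_cm}, the critical points of $f$ are the points of $N_+\cup N_-$, so these are its maximum and minimum sets. By Wang's theorem \cite[Theorem A]{wang}, the extremal sets of a function on a complete manifold with $|\nabla f|^2=a(f)$, $a$ smooth, are submanifolds, and the regular level sets are tubes around each of them.

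Away from $N_\pm$, the function $r=g^{-1}\arccos f$ has unit gradient. Its gradient lines are geodesics of length $\pi/g$ from $N_+$ to $N_-$. Hence $r$ and $\pi/g-r$ are the distances to $N_+$ and $N_-$, and the flow of $\nabla r$ gives the two diffeomorphisms. At the points of $N_\pm$, the Hessian of $f$ is $\mp g^2$ times the normal projection. Comparing its trace with \eqref{eq_cm} gives the codimensions. They are at least two, so $M\setminus N_\mp$ is connected, and so is $N_\pm$.

Along a normal geodesic of $N_+$ we have $f(\gamma_\xi(t))=\cos gt$ for small $t$, hence for all $t$. Since $\gamma_\xi$ has period $\pi$, the integer $g$ is even. Together with $g(m_++m_-)=44$, this gives $g\in\{2,4,22\}$. Finally, \eqref{eq_cm} implies \eqref{eq_lap_r}, which integrates to \eqref{eq_theta_focal}.
\end{proof}

\section{The multiplicities}\label{sec_mult}

As in the introduction, we assume that $m_+\geq m_-$ and put $N=N_+$. The symbols $T$, $E$ and $\hS_\xi$ refer to a point $p$ of $N$. When $g=4$, Lemma \ref{lem_density} and \eqref{eq_theta_focal} show that the eigenvalues of $\hS_\xi$ are $1$, $0$ and $-1$, with multiplicities $m_-$, $m_+$ and $m_-$. By Lemma \ref{lem_algebra}(i) and (ii), every unit vector $\xi\in E$ then satisfies
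\begin{align}\label{eq_cubic}
	\hS_\xi^3=\hS_\xi,\qquad \rank\hS_\xi=2m_-,\qquad \dim(E\cap L_\xi)\geq8-m_-.
\end{align}

\begin{proposition}\label{prop_mult}
Either $g=2$ and $N$ is a point, or $(g,m_+,m_-)=(4,7,4)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop_structure}, $M$ is the union of two disc bundles over $N_+$ and $N_-$, whose common boundary is $\Sigma_0=f^{-1}(0)$.

Suppose that $g=2$. The only zero of $\theta_\xi$ in $(0,\pi)$ is $\pi/2$, so $\hS_\xi=0$. By Lemma \ref{lem_algebra}(i), $L_\xi\subset E$ for every unit vector $\xi\in E$. Since $\dim E=m_++1\geq12$, the space $E$ contains two distinct lines. Hence $E=T_pM$, and $N$ is a point.

Suppose that $g=4$, so that $m_-\leq5$ and $\dim E=12-m_-$. If $m_-\leq3$, then $E$ is not contained in a line. Applying \eqref{eq_cubic} to vectors in two distinct lines gives $2(8-m_-)\leq12-m_-$, a contradiction. If $m_-=5$, then $\dim N_+=9$ and $\dim N_-=10$. Closed manifolds of odd dimension have Euler characteristic zero, so
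\[
	3=\chi(M)=\chi(N_+)+\chi(N_-)-\chi(\Sigma_0)=\chi(N_-).
\]
But $N_-$ is homotopy equivalent to $M\setminus N_+$, which is simply connected because $N_+$ has codimension seven. So $N_-$ is orientable, its intersection form in degree five is skew, and $\chi(N_-)$ is even. This contradiction shows that $m_-=4$.

Finally, suppose that $g=22$. Then $m_\pm=1$, and $\Sigma_0$ is a circle bundle over each of $N_\pm$. Let $\Phi$ be the homotopy fiber of the inclusion $\Sigma_0\to M$. For a union of two disc bundles whose common boundary is a circle bundle on both sides, Grove and Halperin \cite[Section 1]{gh} proved that $\Phi$ is a nilpotent space with the rational homotopy type of
\[
	\Sph^1\times\Sph^1\times\Omega\Sph^3,\qquad \Sph^1\times\Sph^3\times\Omega\Sph^5\qquad\text{or}\qquad \Sph^3\times\Sph^3\times\Omega\Sph^7.
\]
In each case $\pi_{22}(\Phi)\otimes\Q=0$, so $\pi_{23}(\Sigma_0)\otimes\Q\to\pi_{23}(M)\otimes\Q$ is onto. The target is $\Q$, because the minimal model of $\Q[x]/(x^3)$ has generators in degrees $8$ and $23$. On the other hand, the inclusion factors through the complement of a point, which is homotopy equivalent to $\Sph^8$, and $\pi_{23}(\Sph^8)$ is finite. This is a contradiction.
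\end{proof}

\section{Eight-dimensional focal sets}\label{sec_eight}

The remaining case is decided by linear algebra at a single point of $N$.

\begin{theorem}\label{thm_eight}
If $(g,m_+,m_-)=(4,7,4)$, then, at every point of $N$, the normal space is not a line and $\II=0$.
\end{theorem}

\begin{proof}
Here $\dim T=\dim E=8$, and \eqref{eq_cubic} holds with $m_-=4$.

Suppose that $E$ is a line. Then $B_\xi=0$ for every unit vector $\xi\in E$. So $S_\xi$ has rank eight and $S_\xi^3=S_\xi$, that is, $S_\xi^2=\Id$. By polarization, the shape operators $S_1,\ldots,S_8$ of an orthonormal basis of $E$ satisfy
\[
	S_\alpha S_\beta+S_\beta S_\alpha=2\delta_{\alpha\beta}\Id.
\]
The complex Clifford algebra on eight generators is the algebra of $16\times16$ matrices, which has no module of dimension eight. Hence $E$ is not a line.

Let $\mathcal L$ be the set of lines $L$ such that $W_L=E\cap L$ is nonzero, with the topology induced from the sphere $\Sph^8$ of all lines. It is compact and has more than one element. Each $W_L$ has dimension at least four by \eqref{eq_cubic}, and distinct lines meet only at the origin. Therefore
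\begin{align}\label{eq_spread}
	\dim W_L=4,\qquad E=W_L\oplus W_{\tilde L}\qquad\text{for distinct }L,\tilde L\in\mathcal L.
\end{align}

We claim that $\mathcal L$ is a closed topological four-manifold. Fix $L_0\in\mathcal L$ and $z_0\in E\setminus W_{L_0}$. By \eqref{eq_spread}, each $W_L$ with $L\neq L_0$ meets the affine space $z_0+W_{L_0}$ in exactly one point. This point is continuous in $L$, because intersections of constant dimension vary continuously. Hence $z\mapsto L_z$ is a homeomorphism from $z_0+W_{L_0}\cong\R^4$ onto $\mathcal L\setminus\{L_0\}$. Two such charts cover $\mathcal L$, which proves the claim.

For $L\in\mathcal L$, let $T_L^0=T\cap L^\perp$, and let $T_L^1$ be its orthogonal complement in $T$. Let $\xi\in W_L$ be a unit vector. By Lemma \ref{lem_algebra}(i) and \eqref{eq_spread}, $B_\xi$ has rank four, $\im B_\xi=T_L^1$, and both subspaces have dimension four. Since $\rank\hS_\xi=8$, Lemma \ref{lem_algebra}(ii) shows that the form $S_\xi$ vanishes on $T_L^0$. By Lemma \ref{lem_algebra}(iv), it also vanishes on $T_L^1$. Thus
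\begin{align}\label{eq_half}
	\II(X,X)\perp W_L\qquad\text{for every }X\in T_L^0\cup T_L^1.
\end{align}

For $L\neq\tilde L$, the lines $L^\perp$ and $\tilde L^\perp$ are distinct, so $T=T_L^0\oplus T_{\tilde L}^0$. Taking orthogonal complements gives $T_L^1\cap T_{\tilde L}^1=0$. For $\varepsilon\in\{0,1\}$, the set
\[
	\{(L,X):\ L\in\mathcal L,\ X\in T_L^\varepsilon,\ |X|=1\}
\]
is a bundle of three-spheres over $\mathcal L$, hence a closed seven-manifold. We have just seen that $(L,X)\mapsto X$ maps it injectively into the unit sphere $\Sph^7$ of $T$. The image is compact, and it is open by invariance of domain, so it is the whole sphere.

Given a unit vector $X\in T$, there are therefore $L,\tilde L\in\mathcal L$ with $X\in T_L^0\cap T_{\tilde L}^1$. They are distinct, because $T_L^0\perp T_L^1$. By \eqref{eq_half} and \eqref{eq_spread}, $\II(X,X)$ is orthogonal to $W_L+W_{\tilde L}=E$. Hence $\II(X,X)=0$, and $\II=0$ by symmetry.
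\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_focal}]
This follows from Proposition \ref{prop_mult} and Theorem \ref{thm_eight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Propositions \ref{prop_global} and \ref{prop_structure}, an isoparametric hypersurface is an open part of a tube of radius less than $\pi/g$ around $N$. If $g=2$, then $N$ is a point. If $g=4$, then $N$ is a closed connected totally geodesic submanifold of dimension eight. Its tangent spaces are not lines, by Theorem \ref{thm_eight}, so $N=\HP$ by Wolf's classification. Conversely, the hypersurfaces in (i) and (ii) are principal orbits of actions of cohomogeneity one \cite{iwata}, and hence they are isoparametric.
\end{proof}

\begin{remark}
In the Cayley hyperbolic plane, the block $B_\xi^*$ of \eqref{eq_hat} changes sign. The resulting operator is not symmetric, and it can be nilpotent without vanishing. Our argument therefore gives no classification in that space.
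\end{remark}

\section{Polar foliations}\label{sec_polar}

Let $\F$ be a nontrivial polar foliation of $M$, of codimension $j$. Its leaves are closed, since $M$ is simply connected \cite{lytchak1}. We use the following facts from \cite{alexandrino,toeben,at}. The last one also uses the Euclidean theory of \cite{terng}.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=*]
\item \emph{Equifocality.} Regular leaves have flat normal bundle, and the gradient of a function which is constant on leaves is parallel along them. If $\zeta$ is a parallel normal field on a connected open part of a regular leaf, then $y\mapsto\exp_y\zeta(y)$ is a submersion into a leaf. Any one regular leaf determines $\F$.
\item \emph{Slice theorem.} The normal space $E$ of the leaf through $p$ carries a Euclidean polar foliation, called the slice foliation, whose leaves lie in spheres around the origin and are permuted by dilations. Near the origin, $\exp_p$ maps its leaves onto the components of the intersections of the leaves of $\F$ with the normal disc. Its sections are the tangent spaces of the sections through $p$, and they cover $E$.
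\item \emph{Holonomy.} Let $\Pi$ and $\Pi'$ be sections, and let $p\in\Pi$ and $p'\in\Pi'$ lie in the same leaf. There is a local isometry from $\Pi$ to $\Pi'$, taking $p$ to $p'$, whose differential $\iota$ is such that $\exp_pv$ and $\exp_{p'}\iota v$ lie in the same leaf for every $v\in T_p\Pi$.
\item \emph{Walls.} The singular points of a section form a finite union of complete totally geodesic hypersurfaces $H$, called walls. Each wall has a multiplicity $m_H\geq1$, and the leaf through $z$ has dimension $16-j-\sum_{H\ni z}m_H$. The reflection of the section in a wall maps each point into its own leaf.
\end{enumerate}

If $j=1$, let $\xi$ be a local unit normal field of a regular leaf. By (P1), the zeros of $\theta_{\xi(y)}$ and their orders do not depend on $y$. They determine $\theta_{\xi(y)}$ by Lemma \ref{lem_density}, so the leaf is isoparametric. Theorem \ref{thm_main} and (P1) then give case (i) of Theorem \ref{thm_polar}. We assume from now on that $j\geq2$. In this section, $N$ denotes the leaf through a point $p$ of a section $\Pi$.

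\begin{lemma}\label{lem_count}
Let $\xi\in T_p\Pi$ be a unit vector such that $\gamma_\xi$ is not contained in a wall. For $0<t<\pi$, the multiplicity of $\cot t$ as an eigenvalue of $\hS_\xi$ is
\[
	\delta(t)+\sum_{H\ni\gamma_\xi(t)}m_H,
\]
where $\delta(t)$ is the multiplicity of $\gamma_\xi(t)$ as a conjugate point of $p$ in $\Pi$.
\end{lemma}

\begin{proof}
At a regular point of $\gamma_\xi$, extend $\gamma_\xi'$ to a parallel normal field along the leaf. The corresponding geodesics cross the same leaves at the same times, orthogonally. Their variation fields form a space $\mathcal J$ of $N$-Jacobi fields of dimension $16-j$. By (P1), the values of $\mathcal J$ at time $t$ span the tangent space of the leaf through $\gamma_\xi(t)$, so they are normal to $\Pi$. A complement of $\mathcal J$ is given by the $(j-1)$-dimensional space of Jacobi fields of $\Pi$ which are orthogonal to $\gamma_\xi'$ and vanish at $p$. The assertion follows from (P4) and Lemma \ref{lem_density}.
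\end{proof}

\begin{proposition}\label{prop_section}
The sections are real projective planes, and $\sum_Hm_H=21$. The walls of a section, lifted to $\R^3$, are the mirrors of a reflection group of type $A_1\times I_2(n)$, with $n\geq2$, or of type $B_3$.
\end{proposition}

\begin{proof}
Take $p$ regular, so that $\hS_\xi$ has size $23-j\geq15$. By Wolf's list, the conjugate points of $\Pi$ account for at most seven eigenvalues. So there is at least one wall. Since $\CP$ and $\HP$ have no totally geodesic hypersurfaces, $\Pi$ is $\RP$ or a sphere $\Sph^j$ of curvature four.

Suppose that $\Pi$ is a sphere. By (P3), so is every section. Choose $\xi$ such that $\gamma=\gamma_\xi$ meets no two walls at the same point. This geodesic crosses each wall twice in $(0,\pi)$, and $\delta(\pi/2)=j-1$. Lemma \ref{lem_count} gives
\begin{align}\label{eq_sphere_count}
	2\sum_Hm_H=24-2j.
\end{align}
Let $z=\gamma(t)$ lie in the wall $H$. The vectors of $T_zH$ are point leaves of the slice foliation at $z$, so they are tangent to every section through $z$. The tangent space of each section lies in a line, and $T_zH\neq0$, so this line is always $L_{\gamma'(t)}$. By (P2), the normal space of the leaf through $z$ is contained in $L_{\gamma'(t)}$.

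Let $J\in\mathcal J$ be a nonzero field with $J(t)=0$. Then $J'(t)$ is orthogonal to the values of $\mathcal J$, so it lies in $L'_{\gamma'(t)}$. By \eqref{eq_jacobi}, $J(s)$ is $\sin2(s-t)$ times a parallel field. Hence $J(0)$ is an eigenvector of $S_\xi$, with eigenvalue $2\cot2t$, in the space $T\cap L_\xi$, which has dimension $8-j$. The map $J\mapsto J(0)$ is injective on $\mathcal J$, and each eigenvalue corresponds to two values of $t\in(0,\pi)$. Therefore $2\sum_Hm_H\leq2(8-j)$, which contradicts \eqref{eq_sphere_count}.

Thus $\Pi=\RP$ and $j=2$. Now $\delta=0$, and $\gamma_\xi$ crosses each wall once, so $\sum_Hm_H=21$. By (P4), the walls lift to the mirrors of a finite reflection group of $\R^3$, which preserves the multiplicities. The group has rank three, since a point lying in all walls would have a leaf of dimension $14-21$. In types $A_3$ and $H_3$ all mirrors are conjugate, and their number, $6$ or $15$, does not divide $21$. This leaves the two stated types.
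\end{proof}

We use homogeneous coordinates $[x_1:x_2:x_3]$ on $\Pi$, coming from an orthonormal basis of $\R^3$, and we take $p=[0:0:1]$. Let $\xi_1,\xi_2$ be the corresponding orthonormal basis of $T_p\Pi$. Since $\Pi$ has curvature one, $L_{\xi_2}=L_{\xi_1}^\perp$. A wall which does not contain $p$ has an equation $x_3=c_1x_1+c_2x_2$. By Lemma \ref{lem_count}, the eigenvalues of $\hS_\xi$, for $\xi=s_1\xi_1+s_2\xi_2$, are the numbers
\begin{align}\label{eq_eigen}
	c_1s_1+c_2s_2,
\end{align}
one for each such wall, repeated according to its multiplicity. This holds for generic unit vectors $\xi$, and for all of them by continuity.

\begin{proposition}\label{prop_reducible}
In type $A_1\times I_2(n)$, the foliation $\F$ is congruent to one of $\F_0,\ldots,\F_3$.
\end{proposition}

\begin{proof}
Choose the coordinates so that the mirror of $A_1$ is $x_3=0$. This is the only wall which misses $p$, so $\hS_{\xi_1}$ and $\hS_{\xi_2}$ vanish by \eqref{eq_eigen}. By Lemma \ref{lem_algebra}(i), $T$ is orthogonal to $L_{\xi_1}+L_{\xi_2}=T_pM$. Hence $N=\{p\}$, the operators $\hS_\xi$ have size seven, and the wall $x_3=0$ has multiplicity seven.

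The slice foliation restricts to an isoparametric family of the unit sphere $\Sph^{15}$. Let $G$ be one of its hypersurfaces. Apply (P1) to the gradient of the distance to $p$. It shows that $h(G)=\exp_p(\frac\pi2G)$ is the leaf through a point which lies only in the wall $x_3=0$. This leaf has dimension seven, so $G$ is everywhere tangent to the fibers of $h$, and it is a union of fibers.

Since $h$ is a Riemannian submersion with totally geodesic fibers, the sets $h(G)$ are parallel hypersurfaces of $\Sph^8$ with constant mean curvature. By \cite{munzner}, their number $g'$ of distinct principal curvatures belongs to $\{1,2,3,4,6\}$ and divides twice their dimension, which is $14$. So $g'\leq2$. By \cite{cartan}, they are the principal orbits of a conjugate of $\SO(a+1)\times\SO(8-a)$, for some $0\leq a\leq3$. The isotropy group acts on $\Sph^8$ as $\SO(9)$, so $\F$ is congruent to $\F_a$.
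\end{proof}

\begin{proposition}\label{prop_irreducible}
In type $B_3$, the foliation $\F$ has exactly one leaf of dimension at most four. This leaf is a totally geodesic $\RP$ or $\CP$, and it determines $\F$.
\end{proposition}

\begin{proof}
The walls are $x_i=0$, with multiplicity $\ell$, and $x_i=\pm x_{i'}$, with multiplicity $m$. Since $3\ell+6m=21$, we have $\ell=7-2m$ and $m\leq3$. In particular, $\ell\neq m$. Two walls of each kind contain $p$, so $\dim N=14-2\ell-2m=2m$.

By \eqref{eq_eigen}, the nonzero eigenvalues of $\hS_{\xi_1}$ and of $\hS_{\xi_2}$ are $1$ and $-1$, each with multiplicity $m$. By Lemma \ref{lem_algebra}(i) and (ii), the spaces $T\cap L_{\xi_2}$ and $T\cap L_{\xi_1}$ have dimension at least $m$. Hence both have dimension $m$, and
\begin{align}\label{eq_split}
	T=(T\cap L_{\xi_1})\oplus(T\cap L_{\xi_2}).
\end{align}
It follows that $|B_{\xi_i}|^2=m$. Lemma \ref{lem_algebra}(iii) gives
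\[
	|S_{\xi_i}|^2=|\hS_{\xi_i}|^2-2|B_{\xi_i}|^2=2m-2m=0.
\]
By (P3), this computation applies to every section through every point of $N$, and by (P2) these sections cover the normal spaces. So $N$ is totally geodesic. By \eqref{eq_split}, $T$ is not contained in a line. Wolf's list gives $N=\RP$ with $m=1$, or $N=\CP$ with $m=2$. The other two vertices of a chamber lie in leaves of dimensions $14-3m$ and $7+m$, so every other leaf has dimension at least eight.

It remains to recover $\F$ from $N$. For $p\in N$, let
\[
	\mathcal E_p=\{\xi\in E:\ |\xi|=1,\ L_\xi\cap T\neq0\},
\]
which depends only on $N$. The lines which meet the tangent space of $\RP$ or $\CP$ nontrivially correspond to its real or complex lines. They form a sphere $\Sph^m$, and each of them meets $E$ in dimension $8-m$. Thus $\mathcal E_p$ is a closed connected manifold of dimension seven.

A unit vector of a section $T_p\Pi'$ lies in a slice leaf of dimension $14-\ell-2m=7$ if and only if it is tangent to a wall of multiplicity $\ell$. By \eqref{eq_split}, applied to $\Pi'$, such vectors belong to $\mathcal E_p$. Hence the slice leaf through $\xi_1$ is a closed seven-manifold contained in $\mathcal E_p$, and so it equals $\mathcal E_p$. The slice foliation of the unit sphere of $E$ is therefore the family of tubes around $\mathcal E_p$.

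Fix a small $t>0$ and an angle $0<\varphi<\pi/4$. By (P2) and (P3), the closed $14$-manifold
\[
	\{\exp_p(t\xi):\ p\in N,\ \xi\perp T_pN,\ |\xi|=1,\ \operatorname{dist}(\xi,\mathcal E_p)=\varphi\}
\]
lies in a single leaf, so it is a regular leaf. It depends only on $N$, and it determines $\F$ by (P1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_polar}]
Codimension one was treated at the beginning of this section. In higher codimension, Propositions \ref{prop_section} to \ref{prop_irreducible} leave the four foliations $\F_a$ and at most two others, since the totally geodesic $\RP$ and $\CP$ are unique up to congruence.

The groups $\SO(3)\cdot\mathrm{G}_2$ and $\SU(3)\cdot\SU(3)$ act polarly on $M$, with cohomogeneity two and without fixed points, and they have orbits $\RP$ and $\CP$, respectively \cite{gk,pt}. So they realize the two cases of Proposition \ref{prop_irreducible}.

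The foliations $\F_a$ are polar by Appendix \ref{app_examples}, and they are distinguished by the dimensions of their leaves. The groups $\Spin(8)$, $\mathrm{U}(1)\cdot\Spin(7)$ and $\SU(2)\cdot\SU(4)$ fix $p$ and act polarly with cohomogeneity two \cite{pt}. On $\Sph^8$ they act as $\SO(a+1)\times\SO(8-a)$ for $a=0,1,2$, so their orbit foliations are $\F_0$, $\F_1$ and $\F_2$.

Finally, the components of $h$ are the quadratic forms of a Clifford system of nine matrices on $\R^{16}$. The slice foliation of $\F_3$ at $p$ is the Clifford family defined by four of these matrices. It has multiplicities $(3,4)$ and is inhomogeneous \cite{ot,fkm}. A group with orbit foliation $\F_3$ would fix $p$ and act transitively on the leaves of this family. Hence $\F_3$ is inhomogeneous.
\end{proof}

\appendix

\section{The foliations with a point leaf}\label{app_examples}

We check that \eqref{eq_Fa} defines a polar foliation. Since $h$ is a Riemannian submersion with connected totally geodesic fibers, the sets $h^{-1}(O)$ form an isoparametric family of $\Sph^{15}$ whose normal great circles are horizontal. Their dilates form a polar foliation of $T_pM$. Each of its sections $V$ is spanned by orthonormal vectors $\xi$ and $\eta$ with $\eta\perp L_\xi$. So $V$ has curvature one, and $\exp_pV$ is a totally geodesic $\RP$.

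On $M\setminus\Sph^8$, the partition $\F_a$ is the image of this Euclidean foliation under $\exp_p$. The set $M\setminus\{p\}$ is a normal disc bundle of $\Sph^8$, and there the leaves are the bundles of spheres of constant radius over the orbits $O$. Hence $\F_a$ is a smooth singular foliation.

By \eqref{eq_jacobi}, for $0<t<\pi/2$ the differential of $\exp_p$ at $t\xi$ acts, in a parallel frame, by a scalar on each of $\R\xi$, $L'_\xi$ and $L_\xi^\perp$. The Euclidean leaves are tangent to $L'_\xi$ and orthogonal to $\xi$, so this differential maps normal spaces onto normal spaces. Thus, on $M\setminus\Sph^8$, the vectors normal to the leaves are exactly those tangent to the planes $\exp_pV$.

At a point $z=h(\xi)$ of $\Sph^8$, the tangent space of $\exp_pV$ is spanned by $\gamma_\xi'(\pi/2)$ and $\mathrm{d}h(\eta)$. As $\xi$ runs over $h^{-1}(z)$, the first vector runs over the unit normal vectors of $\Sph^8$ at $z$. For fixed $\xi$, the second runs over the unit vectors tangent to $\Sph^8$ and normal to $O$. So the same description holds at $z$.

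Consequently, a geodesic normal to one leaf lies in a plane $\exp_pV$, and it is normal to every leaf it meets. Hence $\F_a$ is a singular Riemannian foliation, and these planes are its sections.

\end{document}
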